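# Distance Oracles for Excluded-minor Graphs in Linear Time

Claude

*Autonomous unpublished manuscript*

## Abstract

An approximate distance oracle is a data structure that reports the distance between any two vertices of a graph within factor $1+\epsilon$. Our main result is a deterministic algorithm that builds such an oracle, for an edge-weighted $n$-vertex graph excluding a fixed minor, in time $n\cdot\mathrm{poly}(1/\epsilon)$. Queries take worst-case constant time, independent of $\epsilon$. For fixed $\epsilon$, the preprocessing time, space and query time are thus all optimal, which to our knowledge was not known even for planar graphs.

The algorithm adapts the iterative size reduction that Braverman, Jiang, Krauthgamer and Wu (SODA 2021) introduced for clustering coresets. Each iteration uses a terminal embedding to replace every vertex by a single representative in a much smaller excluded-minor graph.

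As applications, we approximate the diameter, the radius, all eccentricities and all sums of distances in linear time. For the diameter of a planar graph, the previous bound was $O_\epsilon(n\log n)$.

## 1 Introduction

Let $G$ be an undirected edge-weighted graph with $n$ vertices and shortest-path metric $d_G$. A *$(1+\epsilon)$-approximate distance oracle* receives two vertices $u,v$ and returns a number between $d_G(u,v)$ and $(1+\epsilon)\,d_G(u,v)$. Its performance is measured by preprocessing time, space and query time.

Thorup [Tho04] and Klein [Kle02] designed oracles of near-linear size for planar graphs, and Abraham and Gavoille [AG06] extended them to graphs that exclude a fixed minor. A long effort to remove the logarithmic factors followed [KKS11, GX19, CS19]. Linear space and constant query time were achieved together by Le and Wulff-Nilsen [LW21] for planar graphs, and by Chang et al. [CCL+24] for excluded-minor graphs. The preprocessing time remained superlinear in both cases, which leaves the following question.

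**Question 1.1.** Can a $(1+\epsilon)$-approximate distance oracle with constant query time be constructed in linear time, for planar graphs or more generally for excluded-minor graphs?

### 1.1 Our Results

**Overview.** We answer Question 1.1 positively for every excluded minor. We use the word RAM, with positive integer edge weights that fit in a word. Throughout, $h\ge5$ is fixed, and $O(\cdot)$ and $\mathrm{poly}(\cdot)$ may depend on $h$.

**Theorem 1.2.** Given a $K_h$-minor-free edge-weighted simple graph with $n$ vertices and $0<\epsilon<1$, one can deterministically construct a $(1+\epsilon)$-approximate distance oracle in time and space $n\cdot\mathrm{poly}(1/\epsilon)$. Its worst-case query time is $O(1)$, independent of $n$ and $\epsilon$.

*Table 1: $(1+\epsilon)$-approximate distance oracles. The preprocessing column is for fixed $\epsilon$.*

| Graphs | Preprocessing | Space | Query | Reference |
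|---|---|---|---|---|
| Planar | $n\,\mathrm{polylog}\,n$ | $O(\epsilon^{-1}n\log n)$ | $O(\epsilon^{-1})$ | [Tho04, Kle02] |
| Planar | $n\,\mathrm{polylog}\,n$ | $2^{O(1/\epsilon)}n\,\mathrm{polylog}\,n$ | $O(1)$ | [GX19] |
| Planar | $n\,\mathrm{polylog}\,n$ | $O(\epsilon^{-2}n)$ | $O(\epsilon^{-2})$ | [LW21] |
| Excluded-minor | $\mathrm{poly}(n)$ | $O(n)$ | $O(\epsilon^{-2}\log^2n)$ | [KKS11] |
| Excluded-minor | $\mathrm{poly}(n)$ | $2^{\mathrm{poly}(1/\epsilon)}n$ | $2^{\mathrm{poly}(1/\epsilon)}$ | [CCL+24] |
| Excluded-minor | $O(n)$ | $\mathrm{poly}(1/\epsilon)\,n$ | $O(1)$ | Theorem 1.2 |

The degree of our polynomial in $1/\epsilon$ is large, and we have not optimized it. For planar graphs, the space bound of [LW21] has a better dependence on $\epsilon$.

**Applications: Linear-time Approximation Schemes.** For the $(1+\epsilon)$-approximate diameter of a weighted planar graph, the running time went from $O_\epsilon(n\log^4n)$ [WY16] to $O_\epsilon(n\log^2n)$ [CS19] and then to $O_\epsilon(n\log n)$ [CKT22]. We obtain time $n\cdot\mathrm{poly}(1/\epsilon)$ in every excluded-minor graph, and in fact approximate the eccentricities of all vertices (Corollary 5.2). The same time suffices for the sum of distances from every vertex, and hence for closeness centrality, the median and the Wiener index (Corollary 5.1).

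### 1.2 Technical Contributions

**Iterative Size Reduction.** Braverman et al. [BJKW21] obtain small coresets by feeding a weak size reduction its own output. The errors of successive rounds form a geometric sequence, so their sum is comparable to the largest one.

We use this principle to save time rather than size. One round with error $\eta$ shrinks the graph by factor $\eta$ and spends $\mathrm{poly}(1/\eta)$ time per edge. The first round has $\eta=\Theta(\epsilon)$. Later rounds are more accurate and more expensive per edge, but the earlier shrinkage pays for them. Thus the total error and the total time are both dominated by the first round, up to a constant.

**Terminal Embeddings.** A round divides the graph into regions of size $\mathrm{poly}(1/\eta)$ and treats their boundary vertices as terminals. As in [BJKW21], we approximate only the distances from the terminals to all vertices, using vertex-dependent portals on shortest-path separators and a shattering bound.

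We need a number of distance profiles that is *linear* in the number of terminals and polynomial in $1/\eta$. Every vertex is then replaced by one representative with the same profile, up to an additive offset. Having one representative instead of a set of portals is what prevents queries from branching.

**Keeping the Graph Minor-free.** To iterate, we replace each region by a small minor that preserves the distances between representatives. Chang and Conroy [CC25] construct such minors, but their size bound has a polylogarithmic factor in the aspect ratio, which can exceed the entire size of our regions. We therefore prove a variant for small graphs, modeled on their canonical pairs and detours.

**Finding the Right Round.** A query follows the representatives of its two vertices until they first lie inside one region, and then reads a table. This event is not monotone over the rounds, so a lowest-common-ancestor query does not find it. We constrain the divisions so that the relevant names of all the regions visited by a vertex fit in $O(\log n)$ bits, and compare these names in parallel.

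### 1.3 Related Work

Compressing the regions of a division and then repeating was used in [CKT22, CC25] to construct emulators and minors quickly. Distance patterns were counted via VC-dimension in [LP19], and Joret and Rambaud [JR24] combined VC-dimension with weak coloring numbers to get linear bounds on neighborhood complexity. Our counting argument follows the same pattern for weighted graphs at all scales. Our representatives are also related to the distance tuples in the centroid set of [BJKW21]. The algorithms of Section 5 resemble multipole computations on well-separated pair decompositions [CK95]. For *directed* planar graphs, a near-linear-time diameter approximation was obtained recently in [AKMR26].

## 2 Preliminaries

**Notations.** Intermediate graphs may have parallel edges. A simple $K_h$-minor-free graph has $O(1)$ edges per vertex. We write $a\approx_\eta b$ for $a\in e^{\pm O(\eta)}b$. A *topological minor* is a graph whose edges stand for internally vertex-disjoint paths of the original graph, each weighted by the length of its path.

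**Divisions.** A *division* partitions the edges of a graph into subgraphs called *regions*. The *boundary* $\partial R$ consists of the vertices of $R$ that lie also in another region. The other vertices of $R$ are *interior*. The *cost* of the division is $\sum_R|\partial R|$. If each region is divided further, the resulting cost is at most the old cost plus the costs of the new divisions.

The next lemma combines standard tools, and is proved in Appendix A.

**Lemma 2.1.** Given a $K_h$-minor-free graph with $m$ edges and an integer $t\ge2$, one can compute in time $O(m)$ a division of cost $O(m/t)$ whose regions have at most $3t^{10}$ edges.

**Shattering.** The following argument goes back to [CEV07, BT15].

**Lemma 2.2.** Consider $N$ balls in a connected edge-weighted $K_h$-minor-free graph, and map each vertex to the set of balls that contain it. At most $O(N^{h-1})$ distinct sets arise.

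*Proof.* By the Sauer–Shelah lemma, it suffices to show that no $h$ balls are shattered. Suppose that the balls with centers $p_1,\dots,p_h$ and radii $\rho_1,\dots,\rho_h$ are. Assign every vertex $z$ to the index $k$ minimizing $d(z,p_k)-\rho_k$, breaking ties by index. If $z$ is assigned to $k$, then so is every vertex on a shortest path from $z$ to $p_k$. Some vertex lies in ball $k$ only, so class $k$ is nonempty, connected and contains $p_k$.

Let $v$ lie in exactly the balls $k$ and $k'$. If a vertex on a shortest path from $v$ to $p_k$ or $p_{k'}$ is assigned to $k''$, the triangle inequality puts $v$ in ball $k''$. These paths therefore stay in classes $k$ and $k'$, which are thus adjacent. The classes form a $K_h$ minor, a contradiction. ∎

**Shortest-path Separators.** A *separator hierarchy* of a connected graph $R$ is a rooted tree. Each node $\alpha$ has a connected induced subgraph $R_\alpha$, with metric $d_\alpha$, and a shortest path $S_\alpha$ of $R_\alpha$. The root has graph $R$, and the children of $\alpha$ have the components of $R_\alpha-V(S_\alpha)$.

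**Lemma 2.3** ([AG06], see also [AFGN22]). A connected $K_h$-minor-free graph with $n$ vertices, in which distinct paths have distinct lengths, has a separator hierarchy with $D=O(\log n)$ levels. It is computable in polynomial time.

We write $\alpha\preceq\beta$ if $\alpha$ is an ancestor of $\beta$ or equals it. The nodes with $v\in R_\alpha$ form a chain that starts at the root and ends at the unique node with $v\in S_\alpha$. Descending from the root gives the following.

**Fact 2.4.** Every connected subgraph $K$ has a node $\alpha$ such that $K\subseteq R_\alpha$ and $K$ meets $S_\alpha$.

## 3 Framework

The framework rests on two lemmas about small graphs, both proved in Section 4. In both, $C$ is a constant, $\eta$ is a power of two that is sufficiently small in terms of $h$ and $C$, and $R$ is a connected $K_h$-minor-free graph with between $1$ and $\eta^{-C}$ edges.

**Lemma 3.1 (Terminal Embedding).** Given a nonempty $B\subseteq V(R)$, one can compute in time $\mathrm{poly}(1/\eta)$ a set $W\supseteq B$ of $2\le|W|\le\eta^{-4h}|B|$ vertices, and for each vertex $v$ a *representative* $\hat v\in W$ and an integer *offset* $o(v)\ge0$, such that
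$$\forall b\in B,\qquad o(v)+d_R(\hat v,b)\approx_\eta d_R(v,b).$$
Every vertex of $B$ is its own representative and has offset $0$.

**Lemma 3.2 (Compression).** Given $W\subseteq V(R)$ with $|W|\ge2$, one can compute in time $\mathrm{poly}(1/\eta)$ a connected topological minor $R'$ of $R$ that contains $W$, has at most $\eta^{-8}|W|$ edges, and satisfies $d_{R'}\approx_\eta d_R$ on $W\times W$.

### 3.1 One Round

Let $t=\eta^{-4h-10}$ and $C=11(4h+10)$. Suppose a connected $K_h$-minor-free graph $G$ has a division of cost $O(M/t)$ into at least two regions, each with at most $3t^{10}$ edges.

Every component of a region contains a boundary vertex. Apply Lemma 3.1 to it, with $B$ being its boundary vertices, and then apply Lemma 3.2 to the resulting set $W$. Let $R'$ be the union of the outputs for region $R$, and let $G'=\bigcup_RR'$. Write $x\sim y$ if $x$ and $y$ are interior to the same region.

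**Lemma 3.3.** The graph $G'$ is connected and $K_h$-minor-free, and has at most $\eta M$ edges. Moreover:

1. If $x\not\sim y$, then $o(x)+d_{G'}(\hat x,\hat y)+o(y)\approx_\eta d_G(x,y)$.
2. If $x$ is a vertex of region $R$, then $\hat x$ is incident to an edge of $R'$.

*Proof.* The graphs $R'$ overlap only in boundary vertices, so $G'$ is a topological minor of $G$. It has $\eta^{-4h-8}\cdot O(M/t)\le\eta M$ edges. A shortest path between two vertices of the sets $W$ splits at boundary vertices into subpaths inside single regions. Hence $d_{G'}\approx_\eta d_G$ on these vertices, and $G'$ is connected. Item 2 holds because each output of Lemma 3.2 is connected and has at least two vertices.

For item 1, let $x$ be interior to $R$, and let $z$ be any vertex that is not interior to $R$. For both $x'=x$ and $x'=\hat x$,
$$d_G(x',z)=\min_{b\in\partial R}\{d_R(x',b)+d_G(b,z)\}.$$
Lemma 3.1 thus gives $o(x)+d_G(\hat x,z)\approx_\eta d_G(x,z)$. For a boundary vertex $x$ this holds trivially for all $z$. Apply this first to $x$ with $z=y$, and then to $y$ with $z=\hat x$. The second application is valid because $\hat x$ lies in a region of $x$ and $x\not\sim y$, so $\hat x\not\sim y$. ∎

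### 3.2 Iterative Size Reduction

We may assume that the input is connected, with $m=O(n)$ edges. We also assume $\epsilon\ge1/m$, since otherwise all distances can be computed in time $\mathrm{poly}(1/\epsilon)$.

**Parameters.** Let $C_1$ be a constant such that the work done per edge in a round with error $\eta$, here and in Section 5, is $O(\eta^{-C_1})$. Let $e_0$ be $\lceil\log_2(1/\epsilon)\rceil$ plus a sufficiently large constant, in particular $e_0\ge2C_1$. Define
$$s_j=e_0+\dots+e_{j-1},\qquad e_j=e_0+\Big\lfloor\frac{s_j}{2C_1}\Big\rfloor,\qquad \eta_j=2^{-e_j},\qquad M_j=m2^{-s_j}.$$
Then $\eta_{j+1}\le\eta_j/2$ and $s_j=O(e_j)$. Put $t_j=\eta_j^{-4h-10}$ and $T_j=2^{s_j}t_j=2^{O(e_j)}$, so that $M_j/t_j=m/T_j$.

Let $L^*$ be the first index with $M_j\le m^{1/3}$. Then $L^*\le s_{L^*}=O(\log m)$. Let $j_1$ be the first index with $2^{s_j}\ge\log m$, or $L^*$ if that is smaller.

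**Blocks.** To make queries fast, the regions of round $j$ will refine a coarser division, whose parts we call *blocks*. The edges of $R'$ inherit the blocks of $R$, so blocks carry over from each graph $G_j$ to the next. Their sizes and their cost can only decrease. There are two epochs.

- For rounds $0\le j<j_1$, divide the input $G_0$ once, using Lemma 2.1 with parameter $T_{j_1-1}$. All these rounds use the same blocks.
- For rounds $j_1\le j<L^*$, divide $G_{j_1}$ with parameter $T_{L^*-1}$ to obtain the blocks of round $L^*-1$. Divide each of them with parameter $T_{L^*-2}$ to obtain the blocks of round $L^*-2$, and so on.

The $T_j$ grow at least geometrically, so the blocks of round $j$ have cost $O(m/T_j)=O(M_j/t_j)$. Computing all blocks takes time $O(m+M_{j_1}(L^*-j_1))=O(m)$.

**Algorithm 1 (Preprocessing).**

1. Let $G_0=G$. For $j=0,1,\dots$, do the following.
   - If $j=L^*$, let all of $G_j$ be one region. Otherwise, divide each block of round $j$ using Lemma 2.1 with parameter $t_j$.
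   - If there is only one region, set $L=j$ and go to step 2.
   - Otherwise, run one round with error $\eta_j$, obtaining $G_{j+1}$, representatives and offsets $o_j$.
2. Build the query structure of Section 3.3.
3. For $j=L,\dots,0$, tabulate the value $\tilde d_j(x,y)$ defined below for all pairs $x\sim_jy$.

Here $\sim_j$ is the relation $\sim$ of round $j$. Let $\tilde d_L=d_{G_L}$. For $j<L$ and vertices $x,y$ of $G_j$, define
$$\tilde d_j(x,y)=\begin{cases}\min\Big\{d_R(x,y),\ \min\limits_{b,b'\in\partial R}\big[d_R(x,b)+\tilde d_{j+1}(b,b')+d_R(b',y)\big]\Big\}&\text{if }x\sim_jy\text{, in region }R,\\[4pt] o_j(x)+\tilde d_{j+1}(\hat x,\hat y)+o_j(y)&\text{otherwise.}\end{cases}\tag{1}$$

**Lemma 3.4.** We have $\tilde d_0\in(1\pm\epsilon/5)\,d_G$. If every $\tilde d_j$ can be evaluated in time $O(1)$ once the tables of rounds $j,\dots,L$ are filled, and step 2 takes time $O(m)$, then Algorithm 1 runs in time $m\cdot\mathrm{poly}(1/\epsilon)$.

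*Proof.* By induction and Lemma 3.3, $G_j$ has at most $M_j$ edges. Indeed, its division has cost $O(M_j/t_j)$, including the cost of the blocks.

We claim that $\tilde d_j\in e^{\pm c(\eta_j+\dots+\eta_{L-1})}d_{G_j}$ for a constant $c$, by downward induction on $j$. The second case of (1) is item 1 of Lemma 3.3. The first case would be exactly $d_{G_j}(x,y)$ if $\tilde d_{j+1}(b,b')$ were replaced by $d_{G_j}(b,b')$, and item 1 applies to the pair $b,b'$. Since $\sum_j\eta_j\le2\eta_0$, the error bound follows.

Round $j$, including its tables, takes time
$$O(M_j\eta_j^{-C_1})\le O\big(m\,2^{C_1e_0}\,2^{-s_j/2}\big).$$
These bounds sum to $m\cdot\mathrm{poly}(1/\epsilon)$. If $L=L^*$, the last table takes time $O(M_L^3)=O(m)$. ∎

### 3.3 Constant-time Queries

**Lemma 3.5.** After $O(m)$ additional preprocessing, every $\tilde d_j(x,y)$ can be evaluated in time $O(1)$, reading only tables of rounds $j,\dots,L$.

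*Proof.* Form a forest on the pairs $(j,x)$ with $x\in V(G_j)$, in which the parent of $(j,x)$ is $(j+1,\hat x)$. It has $O(m)$ nodes. Write $x_k$ for the ancestor of $x$ in round $k$. Build a level-ancestor structure [BF04], and store at each node the sum of the offsets on its path to the root.

By (1), $\tilde d_j(x,y)$ equals the table entry of $(x_k,y_k)$ plus the offsets accumulated by $x$ and $y$, where $k\ge j$ is the first round with $x_k\sim_ky_k$. It remains to find $k$.

**Short names.** Number the regions of round $k<L$ separately inside each block, starting from $1$. Allocate to round $k$ a bit field wide enough that the all-ones string is not a region number.

In the second epoch, a block has $O(T_k^{10})$ edges, so the field has $O(e_k)$ bits. These widths sum to $O(s_{L^*})=O(\log m)$. In the first epoch, $s_{j_1-1}<\log\log m$ and $j_1-1\le s_{j_1-1}/e_0$. The widths therefore sum to
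$$O(j_1e_{j_1-1})=O\big(e_0+(\log\log m)^2\big)=O(\log m).$$
All fields together fit in $O(1)$ words.

Each node $(j,x)$ stores two such strings, $F$ and $\bar F$. If $x_k$ is interior, then field $k$ of both strings is the number of its region. Otherwise, it is all zeros in $F$ and all ones in $\bar F$. The strings of a node are computed from those of its parent in constant time.

**Blocks are monotone.** Each node $(j,x)$ also stores one block of round $j$ that has an edge incident to $x$. For later rounds $k$ of the same epoch, let $\beta_k(x)$ be the block of round $k$ that contains this block.

By item 2 of Lemma 3.3 and induction, $x_k$ is incident to an edge of $\beta_k(x)$. So if $x_k$ is interior, its region lies in $\beta_k(x)$. Consequently, $x_k\sim_ky_k$ if and only if

- $\beta_k(x)=\beta_k(y)$, and
- field $k$ of $F(j,x)$ equals field $k$ of $\bar F(j,y)$.

The blocks of an epoch are nested. Hence the first condition holds on a suffix of the epoch, which one lowest-common-ancestor query [BF00] identifies.

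For the second condition, take the XOR of the two strings. Set a guard bit above every field and subtract $1$ from all fields simultaneously. The guard bits that get cleared mark exactly the equal fields. Mask out the rounds outside the suffix and locate the first marked field, all in $O(1)$ word operations.

If the first epoch contains no match, move to the ancestors in round $j_1$ and search the second epoch. If there is still no match, then $k=L$. ∎

*Proof of Theorem 1.2.* Run Algorithm 1, and answer a query $u,v$ by $(1+\epsilon/3)\,\tilde d_0(u,v)$. The guarantees follow from Lemmas 3.4 and 3.5. ∎

## 4 Terminal Embedding and Compression

We now prove Lemmas 3.1 and 3.2. In this section $d=d_R$, and $n\le2\eta^{-C}$ is the number of vertices of $R$.

Keep only the lightest among parallel edges, and add $\eta2^{-k}$ to the weight of the $k$-th edge. Now distinct paths have distinct lengths, so two shortest paths intersect in at most one subpath. This changes lengths by a factor of at most $1+\eta$, so the outputs can be measured in the original weights.

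Fix a separator hierarchy with $D=O(\log(1/\eta))$ levels. As $\eta$ is small, every fixed power of $D$ is at most $1/\eta$. Only polynomially many scales arise below, and all steps take polynomial time.

**Vertex-dependent Portals.** For an integer $i$, let $r_i=\eta^22^i$. Let $N_{\alpha,i}$ be a maximal subset of $S_\alpha$ with pairwise $d_\alpha$-distances greater than $r_i$. Its elements are called *portals*. Define
$$\Lambda_i(v,\rho)=\{p:\ p\in N_{\alpha,i},\ v\in R_\alpha\text{ and }d_\alpha(v,p)\le\rho\text{ for some }\alpha\}.$$
Since each $S_\alpha$ is a shortest path of $R_\alpha$,
$$|\Lambda_i(v,\rho)|\le D\,(2\rho/r_i+1).\tag{2}$$

### 4.1 Proof of Lemma 3.1

**Part I: Active Terminals.** Order $B$ by farthest-first traversal, and let $B_i$ be the longest prefix whose pairwise distances exceed $r_i$. These sets are nested, and every terminal is within distance $r_i$ of $B_i$. Call $x\in B_i$ *active* if another point of $B_i$ is within distance $2^{i+1}$ of it. Let $A_i$ be the set of active points.

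**Claim 4.1.** $\sum_i|A_i|=O(|B|\log(1/\eta))$.

*Proof.* Let $k=\log_2(4/\eta^2)$. The active points that remain in $B_{i+k}$ are more than $2^{i+2}$ apart. The neighbors witnessing that they are active are therefore distinct and lie outside $B_{i+k}$. Hence $|A_i|\le2|B_i\setminus B_{i+k}|$. Each terminal lies in $B_i\setminus B_{i+k}$ for at most $k$ values of $i$. ∎

**Part II: Representatives and Distortion.** Fix $v\notin B$, let $\lambda=d(v,B)$, and choose $i$ with $\eta2^{i-1}<\lambda\le\eta2^i$. Then $r_i<2\eta\lambda$.

Call a terminal $b$ *near* if $d(v,b)\le2^i$, and *far* otherwise. An additive error of $O(r_i)$ is a relative error of $O(\eta)$ for every terminal. The same is true of an additive error of $O(\lambda)$ for a far terminal.

Let $x$ be the point of $B_i$ closest to $v$, so $d(v,x)\le2\lambda$. For each near $b$, pick $y_b\in B_i$ within distance $r_i$ of $b$. Then $d(x,y_b)\le2^{i+1}$.

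*Case 1: $x$ is not active.* Then $y_b=x$ for every near $b$. Set $\hat v=x$ and $o(v)=d(v,x)$. We have
$$0\le o(v)+d(x,b)-d(v,b)\le2\min\{d(x,b),d(v,x)\}.$$
This is at most $2r_i$ for near $b$, and at most $4\lambda$ for far $b$, as required.

*Case 2: $x$ is active.* Then every $y_b$ is active. Define
$$Z_i=\bigcup_{y\in A_i}\Lambda_i(y,2^{i+1}),\qquad\Pi(v)=\Lambda_i(v,2^{i+1})\cap Z_i.$$
For a near $b$, apply Fact 2.4 to the shortest path from $v$ to $y_b$. The path lies in some $R_\alpha$ and passes within $d_\alpha$-distance $r_i$ of a portal $q\in N_{\alpha,i}$. Thus $q\in\Pi(v)$, and
$$d(v,q)+d(q,b)\le d(v,b)+4r_i.\tag{3}$$
The closest terminal is near, so $\Pi(v)$ is nonempty.

Let $p\in\Pi(v)$ lie on the deepest separator path. The other portals of $\Pi(v)$ belong to the same node or to its ancestors, so $\Pi(v)\subseteq\Lambda_i(p,2^{i+2})$. Define the *signature* of $v$ to consist of $i$, $p$, and the integers
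$$\lceil d(v,q)/r_i\rceil\qquad\text{for all }q\in\Lambda_i(p,2^{i+2}).$$
Choose one vertex with each signature as the representative of all vertices with that signature, with offset $0$.

To bound the distortion, let $v'$ have the same signature as $v$. By (3), $d(v',b)\le d(v,b)+5r_i$ for every terminal $b$ near $v$. Taking $b$ to be the terminal closest to $v$ shows that $d(v,v')\le3\lambda$, which handles the far terminals. So $d(v',b)\le(1+O(\eta))\,d(v,b)$ for all $b\in B$. The reverse inequality follows by symmetry.

**Part III: Counting Signatures.** Since $p\in Z_i$, Claim 4.1 and (2) bound the number of pairs $(i,p)$ by $O(|B|D\eta^{-2}\log(1/\eta))$.

Fix one such pair. All distances in the signature are at most $6\cdot2^i$. The signature is therefore determined by which of the balls with center $q\in\Lambda_i(p,2^{i+2})$ and radius in $\{0,r_i,2r_i,\dots,6\cdot2^i\}$ contain $v$. There are $O(D\eta^{-4})$ such balls, so Lemma 2.2 allows $O((D\eta^{-4})^{h-1})$ signatures.

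Altogether there are at most $\eta^{-4h+1}|B|$ signatures. Let $W$ consist of $B$ and the chosen vertices, plus one more vertex if needed to make $|W|\ge2$. This proves Lemma 3.1. ∎

### 4.2 Proof of Lemma 3.2

We construct a subgraph $H$ that approximates the distances on $W$ and has few vertices of degree at least $3$. We first express these distances through shortest paths that rarely meet at comparable scales. We then reroute long paths through the components formed by much shorter ones.

**Part I: Demands.** This step follows [CGH16]. By [Tho04, Lemma 3.4], for every $x\in W$ and every $\alpha$ with $x\in R_\alpha$, there is a set $C_\alpha(x)\subseteq S_\alpha$ of $O(1/\eta)$ vertices such that
$$\forall z\in S_\alpha\ \ \exists p\in C_\alpha(x),\qquad d_\alpha(x,p)+d_\alpha(p,z)\le(1+\eta)\,d_\alpha(x,z).$$
Create a *demand* $(x,p)$ for each $p\in C_\alpha(x)$. Create also a demand for every two vertices of $\bigcup_xC_\alpha(x)$ that are consecutive along $S_\alpha$. There are $O(|W|D/\eta)$ demands.

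By Fact 2.4, any $x,y\in W$ are joined by a sequence of demands whose distances sum to at most $(1+\eta)\,d(x,y)$. It therefore suffices to approximate the demands.

**Part II: Links.** For a vertex $v$, let $a_i(v)$ be the highest node $\alpha$ with $v\in R_\alpha$ and $d_\alpha(v,S_\alpha)\le r_i$. Fix a portal $p_i(v)\in N_{a_i(v),i}$ within $d_{a_i(v)}$-distance $2r_i$ of $v$.

A *summit* of a path is a vertex $u$ on it for which $a_i(u)$ has minimum depth. By Fact 2.4, $a_i(u)\preceq a_i(z)$ for every vertex $z$ of the path.

An *$i$-link* is a shortest path $Q$ of length at most $2^i$, directed from $u$ to $v\ne u$, such that $u$ is a summit of $Q^\circ:=Q-v$ and $a_i(v)\preceq a_i(u)$. Put $a(Q)=a_i(u)$. Then $Q^\circ\subseteq R_{a(Q)}$ and $Q\subseteq R_{a_i(v)}$.

The *type* of $Q$ is $(p_i(u),p_i(v))$. The shortest $i$-link of each type is called *canonical*.

**Claim 4.2.** Every shortest path of length at most $2^i$ is a concatenation of at most $2D$ $i$-links, ignoring directions.

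*Proof.* Let $v_0$ be a summit, and let $s$ be one of the two endpoints. While $v_k\ne s$, consider the subpath from $s$ up to but excluding $v_k$, and let $v_{k+1}$ be its summit closest to $s$. The subpath from $v_{k+1}$ to $v_k$ is an $i$-link. The depths of $a_i(v_1),a_i(v_2),\dots$ strictly increase, so each side needs at most $D$ links. ∎

**Claim 4.3.**

1. A connected subgraph $K$ of diameter at most $r_j$ meets $P^\circ$ for $O(D^2\eta^{-4})$ canonical $j$-links $P$.
2. Every pair of canonical links $P,Q$ with $P^\circ\cap Q^\circ\ne\emptyset$ can be charged to one of the two, so that each link is charged $O(D^2\eta^{-6})$ times by the links of any one scale.

*Proof.* Let $K$ be a connected subgraph of diameter at most $\rho$, and fix a vertex $z_0\in K$. Consider a $j$-link $P$ of type $(p,p')$ such that $K\subseteq R_{a(P)}$ and $K$ meets $P^\circ$. Then $p\in\Lambda_j(z_0,\rho+2^{j+1})$ and $p'\in\Lambda_j(p,2^{j+1})$. By (2), the number of such canonical links is
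$$O\big(D^2\eta^{-4}(1+\rho/2^j)\big).\tag{4}$$

For item 1, let $\gamma$ be the node that Fact 2.4 gives for $K$. A vertex $z\in K\cap P^\circ$ has $d_\gamma(z,S_\gamma)\le r_j$, so $a(P)\preceq a_j(z)\preceq\gamma$. Hence $K\subseteq R_{a(P)}$, and (4) applies.

For item 2, let $z\in P^\circ\cap Q^\circ$, where $P$ has scale $j$ and $Q$ has scale $i$. The nodes $a(P)$ and $a(Q)$ are comparable. Name the links so that either $a(P)\prec a(Q)$, or $a(P)=a(Q)$ and $j\ge i$. Charge the pair to $Q$.

In the first case $a(P)\prec a_i(z)$, so
$$r_i<d_{a(P)}(z,S_{a(P)})\le2^j+r_j.$$
Thus in both cases $2^i/2^j\le2\eta^{-2}$ and $Q^\circ\subseteq R_{a(P)}$. Apply (4) with $K=Q^\circ$. ∎

**Part III: Selecting Paths.** Regard the demands as pairs of generation $0$. Process each pair of generation less than $C+3$ as follows, discarding pairs of identical vertices.

Suppose its distance is $\Delta\in(2^{i-1},2^i]$. Split its shortest path by Claim 4.2. For each resulting link, from $u$ to $v$, select the canonical link of the same type, say from $u'$ to $v'$. Create the *children* $(u,u')$ and $(v,v')$ in the next generation. The selected links have total length at most $\Delta$. The at most $4D$ children have total distance at most $16Dr_i\le\eta\Delta$.

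The shortest path of a pair of generation $C+3$ is called a *patch*. Its scale is the integer $i$ for which its length lies in $(r_{i-1},r_i]$.

Call the selected links and the patches *items*. There are $q=|W|\eta^{-1}D^{O(1)}$ items, and an item of scale $i$ has length at most $2^i$.

**Part IV: Definition of $H$ and Distortion.** To add a path $Q$ *modulo* a subgraph $F$, walk along $Q$. On reaching a component of $F$, jump to the last vertex of $Q$ in that component and continue. Add the subpaths actually traversed, which we call *fragments*.

Inner vertices of fragments lie outside $F$. If the walk uses $c(Q)$ components, it has at most $c(Q)+1$ fragments. The components used are vertex-disjoint. The endpoints of $Q$ thus become connected by a walk whose length exceeds that of $Q$ by at most $n$ times the largest edge weight in $F$.

Start with $H$ empty and add the items in order of increasing scale. Let $H_i$ be the graph after scale $i$, and let $\ell=\lceil\log_2(n/\eta^2)\rceil$.

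- A patch is added modulo the entire current graph. If its length is $\Delta$, its endpoints get distance at most $\Delta+n2^i\le6\eta^{-C-2}\Delta$.
- An $i$-link is added modulo $H_{i-\ell}$. The extra length is at most $n2^{i-\ell}\le r_i$. This also bounds the diameter of every component of $H_{i-\ell}$.

Consider a pair at distance $\Delta$ that has children. Its distance in $H$ is at most $\Delta+2Dr_i\le(1+\eta)\Delta$, plus the $H$-distances of its children. Summing over the generations, a demand at distance $\Delta$ has $H$-distance at most
$$\frac{1+\eta}{1-\eta}\,\Delta+6\eta^{-C-2}\cdot\eta^{C+3}\Delta=(1+O(\eta))\,\Delta.$$

**Part V: Size Analysis.** We first count fragments. Each item increases the number of components of $H$ by at most one, and a patch changes it by exactly $1-c(Q)$. Hence the sum of $c(Q)$ over all patches is at most $q$.

For links, let $\kappa_i$ be the number of components of $H_i$, and let $q_i$ be the number of items of scale $i$. Let $m_i$ count the components of $H_{i-\ell}$ that share their component of $H_i$ with another component of $H_{i-\ell}$. All fragments of one item lie in one component, so
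$$\kappa_i\le\kappa_{i-\ell}-m_i/2+q_{i-\ell+1}+\dots+q_i.$$
Summing over all $i$ up to the largest scale gives $\sum_im_i\le2\ell q$.

If an $i$-link $Q$ has $c(Q)\ge2$, then all the components it uses are counted in $m_i$, and all but at most one of them meet $Q^\circ$. By item 1 of Claim 4.3, each component meets $Q^\circ$ for $O(D^2\eta^{-4})$ such links. The total number of fragments is therefore $O(\ell D^2\eta^{-4}q)$.

Now let $z$ have degree at least $3$ in $H$, and suppose it is not an endpoint of any fragment. Then fragments of two items $P$ and $Q$ use different pairs of edges at $z$. So $z$ is one of the at most two endpoints of the path $P\cap Q$.

Say that $Q$, of scale $i$, was added after $P$, of scale $j$. Since $z$ was already in $H$ and is an inner vertex of a fragment of $Q$, the item $Q$ is a link and $i-\ell<j\le i$. There are two cases.

- If $P$ is a link, then $z\in P^\circ\cap Q^\circ$. Item 2 of Claim 4.3 allows $O(\ell D^2\eta^{-6}q)$ such pairs.
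- If $P$ is a patch, its length is at most $r_i$. Item 1 allows $O(\ell D^2\eta^{-4}q)$ such pairs.

Hence $H$ has $|W|\eta^{-7}D^{O(1)}$ vertices of degree at least $3$.

Finally, keep the component of $H$ that contains $W$. Repeatedly delete vertices of degree $1$ outside $W$, suppress vertices of degree $2$ outside $W$, and keep only the lightest among parallel edges. Distances on $W$ do not change. The result is a simple $K_h$-minor-free graph on $|W|\eta^{-7}D^{O(1)}$ vertices, so it has at most $\eta^{-8}|W|$ edges. This proves Lemma 3.2. ∎

## 5 Applications: Linear-time Approximation Schemes

Equation (1) expresses each $\tilde d_j$ through $\tilde d_{j+1}$, except on the few pairs with $x\sim_jy$. We can therefore aggregate over all vertices by solving the problem in the next round and correcting for those pairs. In this section $G$ is connected and $K_h$-minor-free.

### 5.1 Sums of Distances

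**Corollary 5.1.** Given nonnegative integer vertex weights $z$, one can $(1+\epsilon)$-approximate $\sum_vz(v)\,d_G(u,v)$ for all vertices $u$ in total time $n\cdot\mathrm{poly}(1/\epsilon)$.

*Proof.* Let $z_j(y)$ be the total weight of the input vertices whose ancestor in round $j$ is $y$. Let $f_j(x)=\sum_yz_j(y)\,\tilde d_j(x,y)$. By (1),
$$f_j(x)=f_{j+1}(\hat x)+\sum_yz_j(y)\big[o_j(x)+o_j(y)\big]+\sum_{y\sim_jx}z_j(y)\big[\tilde d_j(x,y)-o_j(x)-\tilde d_{j+1}(\hat x,\hat y)-o_j(y)\big].$$
The first sum needs only two totals per round. The second has at most $\eta_j^{-C}$ terms, each computable in constant time. Compute $f_L$ directly and then $f_{L-1},\dots,f_0$. The time is bounded as in Lemma 3.4. ∎

### 5.2 Eccentricities, Diameter and Radius

**Corollary 5.2.** One can $(1+\epsilon)$-approximate $\max_vd_G(u,v)$ for all vertices $u$, and hence the diameter and the radius, in total time $n\cdot\mathrm{poly}(1/\epsilon)$.

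*Proof.* Fix a vertex $u_0$. Using $n$ queries, find a power of two $\Delta$ with $\Delta\le\max_v\tilde d_0(u_0,v)<2\Delta$. All eccentricities lie in $[\Delta/3,5\Delta]$, so additive error $O(\epsilon\Delta)$ suffices, after rescaling $\epsilon$.

Round each offset $o_j$ down to a multiple $o'_j$ of $\eta_j\Delta$. Define $d'_j$ by (1), using the same table entries and the rounded offsets. Then $|d'_0-\tilde d_0|\le2\Delta\sum_j\eta_j=O(\epsilon\Delta)$, and every $d'_j$ can be evaluated in constant time.

Let $I_j$ be the set of multiples of $\eta_j\Delta$ in $[0,8\Delta]$, so $I_j\subseteq I_{j+1}$. Write $a\oplus b=\min\{a+b,8\Delta\}$. For $b\in I_j$, let $\mu_j(y,b)$ count the input vertices whose ancestor in round $j$ is $y$ and whose rounded offsets so far have $\oplus$-sum $b$. These counts are computed in order of increasing $j$.

For a threshold $\theta\le8\Delta$ and $a\in I_j$, define
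$$K_j(x,a)=\sum_{y,b}\mu_j(y,b)\,\mathbf 1[a+d'_j(x,y)+b\ge\theta].$$
All terms are nonnegative, so capping at $8\Delta$ does not change any indicator. Hence $K_j(x,a)$ equals $K_{j+1}(\hat x,a\oplus o'_j(x))$ plus
$$\sum_{y\sim_jx}\sum_b\mu_j(y,b)\Big(\mathbf 1[a+d'_j(x,y)+b\ge\theta]-\mathbf 1[a+o'_j(x)+d'_{j+1}(\hat x,\hat y)+o'_j(y)+b\ge\theta]\Big).$$
This takes $\mathrm{poly}(1/\eta_j)$ time per vertex of $G_j$. The base case $K_L$ is computed directly, in time $O(M_L^2\eta_L^{-2})$ when $L=L^*$. That is $m\cdot\mathrm{poly}(1/\epsilon)$, because $M_L^2\le m^{1/3}M_L$, $M_L\le m^{1/3}$ and $\eta_L^{-2}\le m^{1/3}\mathrm{poly}(1/\epsilon)$ for $C_1$ large enough.

Now $K_0(u,0)>0$ if and only if $\max_vd'_0(u,v)\ge\theta$. Trying the $O(1/\epsilon)$ multiples of $\epsilon\Delta$ as $\theta$ completes the proof. ∎

## Appendix A: Proof of Lemma 2.1

We use three known results about $K_h$-minor-free graphs.

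- **Low-diameter decomposition [KPR93].** In linear time one can delete an $O(1/t)$ fraction of the edges, so that any two vertices in one remaining component are $O(t)$ hops apart in the graph before the deletion.
- **Separators [RW09].** In linear time one can find $O(N^{2/3})$ vertices of an $N$-vertex graph whose removal leaves components with at most $2N/3$ vertices.
- **Neighborhood complexity** (see [GHO+17]). The vertices outside a nonempty set $X$ have $O(|X|)$ distinct neighborhoods in $X$.

If $t>m$, return a single region. Otherwise, we first find a set $X$ of $O(m/t)$ vertices whose removal leaves small components.

Put in $X$ all vertices of degree greater than $t$. Apply the low-diameter decomposition to the rest of the graph, and put in $X$ one endpoint of every deleted edge. The remaining components have maximum degree at most $t$, and hence at most $t^{O(t)}$ vertices.

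Next we use the clustering idea of [Fre87]. In each component with at least $t^2$ vertices, cut a spanning tree bottom-up into connected clusters of between $t^2$ and $2t^3$ vertices. Contract the clusters and remove parallel edges. This leaves $N\le2m/t^2$ vertices in total.

Apply separators recursively until every component has at most $t^6$ clusters. The recursion has depth $O(t\log t)$, so it takes time $O(Nt\log t)=O(m)$. Splitting a component of size $s$ removes an $O(s^{-1/3})$ fraction of it. The sizes decrease geometrically, so $O(N/t^2)$ clusters are removed in total. Put their $O(m/t)$ vertices in $X$.

Every component of $G-X$ now has at most $2t^9$ vertices. The at most $2t^{10}$ edges incident to it form a *piece*. Each edge with both endpoints in $X$ is a piece of its own. The *attachment* of a piece is the set of its vertices that lie in $X$.

Contract each component of $G-X$ to a vertex, and subdivide each edge inside $X$. The graph stays $K_h$-minor-free, and the attachments become neighborhoods in $X$. So there are $O(|X|)$ distinct nonempty attachments. By sparsity, their sizes also sum to $O(|X|)$.

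Group the pieces by attachment, using radix sort. Pack each group greedily into regions of at most $3t^{10}$ edges, so that every region but the last has at least $t^{10}$ edges. The boundary of a region is contained in its attachment.

An attachment of size at least $h$ belongs to fewer than $h$ pieces, because $K_{h,h}$ has a $K_h$ minor. The regions with such attachments therefore cost $O(|X|)$, and so do the last regions of all groups. There are at most $m/t^{10}$ other regions, each with fewer than $h$ boundary vertices. The total cost is $O(m/t)$. ∎
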